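# Algebraicity of real quadratic singular moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Darmon and Vonk attach to two real quadratic irrationalities a $p$-adic number, and conjecture that it is algebraic, like a difference of singular moduli. Suppose the two quadratic fields are distinct and $p$ is inert in both. We prove that the logarithms of the Hecke translates of this number, corrected by logarithms of algebraic numbers, are the coefficients of a weight two modular form on $\Gamma_0(p)$. Algebraicity and Shimura reciprocity follow for $p=2,3,5,7,13$, and for every $p$ after applying any Hecke operator that kills $S_2(\Gamma_0(p))$.

## 1. Introduction

Betina and Dimitrov [BD], following [DLR], express first-order deformations of weight one theta series through $p$-adic logarithms of algebraic numbers. They point to Hilbert's twelfth problem for real quadratic fields as a goal of such computations. The proposed real quadratic analogue of the theory of singular moduli is the conjecture of Darmon and Vonk [DV]. We use deformations of theta series to prove it in the cases stated below.

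### 1.1 Results

Fix embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and $\mathbb C_p$, and let $\log$ be the $p$-adic logarithm with $\log p=0$. Let $\tau_1,\tau_2$ be real quadratic irrationalities of discriminants prime to $p$. **We assume that the fields $K_i=\mathbb Q(\tau_i)$ are distinct and that $p$ is inert in both.** The discriminants need not be fundamental or coprime.

Let $\mathcal O_i$ be the order of $\tau_i$, let $H_i$ be its narrow ring class field, and let $\epsilon_i>1$ be its fundamental unit of norm one. Let $\gamma_i\in \mathrm{SL}_2(\mathbb Z)$ have eigenvector $(\tau_i,1)^t$ with eigenvalue $\epsilon_i$. Put
$$L=K_1K_2,\qquad H=H_1H_2,\qquad G=\mathrm{Gal}(H/L),\qquad \sigma_i=[\tau_i]-[\tau_i'].$$

For $a,b\in\mathbb P^1(\mathbb R)$ set $[a]\cdot[b]=\frac12\operatorname{sgn}(b-a)$, with $\infty$ larger than every real number. On divisors of degree zero this is the intersection number of geodesics, and $gX\cdot gY=\operatorname{sgn}(\det g)\,X\cdot Y$.

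Let $M(n)$ be the set of integer matrices of determinant $n$. The finite products
$$R_n(\gamma)(z)=\prod_{x\in M(n)/\pm\gamma_1^{\mathbb Z}}(z-x\tau_1)^{\,x\sigma_1\cdot([\gamma\infty]-[\infty])}$$
form a cocycle of $\mathrm{SL}_2(\mathbb Z)$ modulo constants. The groups $H^1$ and $H^2$ of $\mathrm{SL}_2(\mathbb Z)$ with coefficients in $\mathbb C_p^\times$ are killed by 12. Hence $R_n$ lifts uniquely to a cocycle $\tilde R_n$ with values in $\mathbb C_p(z)^\times\otimes\mathbb Q$. Define
$$P(n)=\tilde R_n(\gamma_2)(\tau_2),\qquad J(n)=\lim_{j\to\infty}P(np^{2j})\in\mathbb C_p^\times\otimes\mathbb Q .$$
Here $\mathbb C_p^\times\otimes\mathbb Q$ is $\mathbb C_p^\times$ modulo roots of unity, and $(\operatorname{ord},\log)$ identifies it with $\mathbb Q\times\mathbb C_p$.

The number $J(n)$ is the value at $\tau_2$ of the $n$-th Hecke translate of the Darmon–Vonk cocycle of $\tau_1$, normalised as in [DPV]. In particular $J(1)$ is the invariant $J_p(\tau_1,\tau_2)$ of [DV], where it is considered up to powers of $\epsilon_1$.

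For $g\in G$, let $\mathfrak b_i$ be an invertible $\mathcal O_i$-ideal with Artin symbol $g|_{H_i}$. Take a basis of $\mathfrak b_i(\mathbb Z\tau_i+\mathbb Z)$ oriented like $(\tau_i,1)$. Define $J_g(n)$ by replacing $\tau_i$ with the ratio of this basis.

**Theorem A.** *There are elements $u(n)\in H^\times\otimes\mathbb Q$, for $n\ge1$, with the following properties.*

1. *For each $g\in G$ there is $a_g\in\mathbb Q\log\epsilon_1+\mathbb Q\log\epsilon_2$ such that*
$$a_g+\sum_{n\ge1}\log\Big(\frac{J_g(n)}{g^{-1}u(n)}\Big)q^n\ \in\ M_2(\Gamma_0(p),\mathbb C_p).$$
2. *$\operatorname{ord}J_g(n)=\operatorname{ord}g^{-1}u(n)$.*
3. *$u(n)$ is a unit above every rational prime that splits in $K_1$ or in $K_2$.*

**Corollary B.** *Let $k_n$ be integers, almost all zero, with $\sum k_na_n(f)=0$ for all $f\in S_2(\Gamma_0(p))$. Put $J=\prod J(n)^{k_n}$ and $J_g=\prod J_g(n)^{k_n}$. Then $J$ is algebraic, and a positive power of it lies in $H$. Moreover $J_g=g^{-1}J$ in $H^\times\otimes\mathbb Q$ up to rational powers of $\epsilon_1,\epsilon_2$. These powers are absent if the relation holds on all of $M_2(\Gamma_0(p))$. In particular:*

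- *$J(1)$ is algebraic for $p=2,3,5,7,13$;*
- *$J(1)/J(p)$ is algebraic for the fifteen primes $p$ such that $X_0(p)/w_p$ has genus zero.*

*Proof.* The form in Theorem A is a cusp form plus $a_g$ times an Eisenstein series with rational coefficients. Apply $\sum k_na_n$ and use part 2. For the last assertion, every cusp form has $a_p=a_1$. ∎

### 1.2 Earlier work and scope

The conjecture has extensive numerical support [DV, GMX]. The closest theorems are these.

- For the *analytic* Dedekind–Rademacher cocycle, the values are Gross–Stark units, by Dasgupta–Kakde [DK] and Darmon–Pozzi–Vonk [DPV].
- Daas [Da] proved an analogue for CM points on Shimura curves by $p$-adic methods.
- Sprehe [Sp] proved the conjectured antisymmetry in $\tau_1,\tau_2$.

Darmon and Vonk have also announced an approach through weight deformations of theta series, which as far as we know concerns norms to $\mathbb Q_p$. We know of no earlier proof of algebraicity for the values themselves.

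We do not prove the whole conjecture. We exclude $K_1=K_2$ and ramified $p$. When $X_0(p)$ has positive genus, we treat only divisors that are principal because of a Hecke relation. We do not bound the power of $J$ that lies in $H$, or prove the conjectured formula for all its valuations.

### 1.3 Method

As in [DPV], we take the ordinary projection of the diagonal restriction of a deformed Hilbert modular form. Formally, $\log J(n)$ is a limit of sums $\sum\pm\log x$ over elements $x\in L$ modulo units. One would like to obtain these sums by deforming a Hecke character of $L$. No such deformation exists, because $\log\epsilon_i\neq0$, and deforming the weight gives only norms.

Modulo $p^m$ the missing character does exist, if it may ramify at two Taylor–Wiles primes [TW]. This introduces an unwanted sum of discrete logarithms. We show that this sum is itself modular, using products of Eisenstein series as in Borisov–Gunnells [BG]. Varying the auxiliary primes then removes them from the level.

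Tame deformations are also used to remove a norm in [DK]. The link between geodesics and diagonal restrictions is studied in [Br]. Working up to bounded torsion follows Pan and Newton–Thorne; see [NT].

### 1.4 Conventions

Reciprocity maps send uniformisers to arithmetic Frobenius elements. Let $E/\mathbb Q_p$ be a large finite extension with integers $\mathcal O$.

We work modulo $p^m$, with auxiliary primes depending on $m$. The letter $C$ denotes an integer that may increase from line to line. It is independent of $m$, of the auxiliary primes, and of all variables (Fourier indices, cusps, Galois elements). We write $a\approx b$ for $a-b\in p^{m-C}\mathcal O$, and put $A=p^{-C}\mathcal O/p^{m-C}\mathcal O$. Thus we may divide by any fixed nonzero number.

A *Katz form* of tame level $N$ is a function on the Igusa tower over the ordinary locus of $X_1(N)$. It has weight two if $d\in\mathbb Z_p^\times$ acts by $d^2$. We use three standard facts [K, H1].

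- **(K1)** A classical form of weight $k$ on $\Gamma_1(Np^r)$ with integral $q$-expansion is a Katz form. On it, $d$ acts by $d^k$ times the diamond operator at $p$. The series $E_2$ is a Katz form of weight two.
- **(K2)** The Igusa tower over a geometric component of $X(N)$ is irreducible, so the $q$-expansion principle holds modulo $p^m$.
- **(K3)** On Katz forms over $\mathcal O$ of weight two and tame level one, $\lim U_p^{k!}$ exists and has image in $M_2(\Gamma_0(p),E)$. For $p\le3$ see also [P, Co].

Call $f\in E[[q]]$ *$N$-modular* if $p^Cf$ is integral and reduces to a Katz form over $\mathcal O/p^m$ of weight two and tame level $N$.

**Lemma 1.1.** *Let $f$ be independent of $m$. Suppose that for every $m$ it is $N$-modular for two coprime values of $N$. Then $\lim U_p^{k!}f\in M_2(\Gamma_0(p),E)$.*

*Proof.* Pull the two forms, of levels $N$ and $N'$, back to a component of level $\Gamma(NN')$. They agree by (K2). The result is invariant under $\mathrm{SL}_2(\mathbb Z/N)\times \mathrm{SL}_2(\mathbb Z/N')$, so it has tame level one. Let $m\to\infty$ and apply (K3). ∎

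## 2. A finite formula for $P(n)$

Let $F$ be the third quadratic subfield of $L$, and let $x\mapsto\bar x$ generate $\mathrm{Gal}(L/F)$. In $F$ we have $p=\mathfrak p\mathfrak p'$, with $\mathfrak p$ given by our embedding. Both primes are inert in $L$ and then split completely in $H$.

Let $\mathbf v_i\in K_i^2$ be proportional to $(\tau_i,1)^t$, with entries that are $p$-adic units. Let $\mathfrak a_i$ be the lattice spanned by these entries. **We identify $M_2(\mathbb Q)$ with $L$ by $x\mapsto\det(\mathbf v_2,x\mathbf v_1)$.** Then $M_2(\mathbb Z)$ becomes $\Lambda=\mathfrak a_1\mathfrak a_2$. Since $p$ is inert, a primitive matrix of rank one becomes a $p$-adic unit. We have $\epsilon_1x=x\gamma_1$ and $\epsilon_2x=\gamma_2^{-1}x$. Put
$$\mathcal E=\epsilon_1^{\mathbb Z}\epsilon_2^{\mathbb Z},\qquad \Delta_if(x)=f(\epsilon_ix)-f(x).$$

For $y\in L^\times$ we have
$$t:=y/\bar y=N_{L/K_1}(y)/N_{L/K_2}(\bar y).\tag{2.1}$$
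So multiplication by $t$ is $x\mapsto \det(g_2)\,g_2^{-1}xg_1$, where $g_i\in \mathrm{GL}_2(\mathbb Q)$ fixes $\tau_i$. Here $\det g_1\det g_2=1$, and both determinants have the sign of $N_{L/\mathbb Q}y$.

Put $\delta=\det(\mathbf v_1,\mathbf v_1')\det(\mathbf v_2,\mathbf v_2')\in F$ and $\nu(x)=x\bar x/\delta$. Writing $w=x\tau_1$, one computes
$$\det x=\operatorname{Tr}_{F/\mathbb Q}\nu(x),\qquad \frac{\nu(x)}{\det x}=\frac{(\tau_2-w)(\tau_2'-w')}{(w-w')(\tau_2-\tau_2')}.$$
For $\det x>0$ let $s(x)=x\sigma_1\cdot\sigma_2$. The cross-ratio shows that $s(x)\ne0$ exactly when $\nu(x)\gg0$. In that case $s(x)$ records the side of $\sigma_2$ on which $w$ lies. So it is a fixed sign times
$$\psi_\infty(x):=\operatorname{sgn}N_{L/K_1}(x).$$

For degree zero divisors $X,Y$ on $\mathbb P^1(\mathbb Q)$ and $\det x>0$, put $I(X,Y)(x)=xX\cdot Y$. Every such divisor is a sum of $\mathrm{SL}_2(\mathbb Z)$-translates of $Z_0=[\infty]-[0]$. For $x=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$,
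$$I(Z_0,Z_0)(x)=\tfrac12(\operatorname{sgn}ac-\operatorname{sgn}bd)=\tfrac14(\operatorname{sgn}a+\operatorname{sgn}d)(\operatorname{sgn}c-\operatorname{sgn}b).\tag{2.2}$$

Call a function on $\mathrm{GL}_2(\mathbb Q)^+$ *finite* if, in each lattice, its support has finitely many points of each determinant. Let $h_{\infty,\infty}(x)$ be $-\frac12\operatorname{sgn}(bd)$ if $c=0$, and $0$ otherwise. For cusps $r_i=g_i\infty$ with $g_i\in \mathrm{SL}_2(\mathbb Z)$, put $h_{r_1,r_2}(x)=h_{\infty,\infty}(g_2^{-1}xg_1)$.

Choosing other $g_i$ of positive determinant changes $h_{r_1,r_2}$ by a finite function. If both determinants are negative, the sign also changes. We claim that
$$I\Big(\sum m_r[r],\sum m'_{r'}[r']\Big)-\sum m_rm'_{r'}h_{r,r'}\quad\text{is finite.}\tag{2.3}$$
It suffices to treat $I(Z_0,Z_0)$. By (2.2) it is finite off the four coordinate hyperplanes, and on $c=0$ it equals $h_{\infty,\infty}$. The other three hyperplanes follow by applying $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ on either side.

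For cusps $\mathbf r=(r_1,r_2)$ let $Z_i=[\gamma_ir_i]-[r_i]$. By (2.3), the function
$$\mathcal D_{\mathbf r}=I(Z_1,Z_2)-\Delta_1\Delta_2h_{r_1,r_2}$$
is finite. Write $\mathcal D=\mathcal D_{(\infty,\infty)}$.

**Proposition 2.1.** *We have $\sum_{\epsilon\in\mathcal E}\mathcal D(\epsilon x)=s(x)$ and $P(n)^2=\prod_{x\in M(n)}x^{\mathcal D(x)}$. The limit $J(n)$ exists.*

*Proof.* Let $(\gamma f)(x)=f(\gamma^{-1}x)$. The finite functions
$$\mathcal D^\gamma=I(Z_1,[\gamma\infty]-[\infty])-\Delta_1(\gamma-1)h_{\infty,\infty}$$
form a cocycle in $\gamma\in \mathrm{SL}_2(\mathbb Z)$, and $\mathcal D^{\gamma_2}=\mathcal D$. An orbit $x\gamma_1^{\mathbb Z}$ meets the support of any $h_{r,r'}$ at most once. Also $\gamma_1^k\infty$ tends to $\tau_1$ or $\tau_1'$ as $k\to\pm\infty$. Telescoping gives
$$\sum_k\mathcal D^\gamma(x\gamma_1^k)=x\sigma_1\cdot([\gamma\infty]-[\infty]).$$
Telescoping again with $\gamma_2$ proves the first formula.

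The products $\prod_{x\in M(n)}\det(\mathbf z,x\mathbf v_1)^{\mathcal D^\gamma(x)}$ form a cocycle of homogeneous functions of $\mathbf z$. Their degree is a homomorphism $\mathrm{SL}_2(\mathbb Z)\to\mathbb Q$, hence zero. Their divisors are those of $R_n(\gamma)^2$. So they equal $\tilde R_n(\gamma)^2$, which proves the second formula.

Finally, $R_{np^{2j}}/R_{np^{2j-2}}$ is the product over the matrices not divisible by $p$. Each coset $x\,\mathrm{SL}_2(\mathbb Z)$ contributes a degree zero divisor within distance $p^{-2j}$ of a point of $\mathbb P^1(\mathbb Q_p)$. The quotient is therefore constant modulo $1+p^{2j}\mathcal O_{\mathbb C_p}$ on the standard affinoid, which contains $\tau_2$. Its twelfth power lifts to a cocycle, and a constant cocycle is killed by 12. This gives convergence. ∎

## 3. Discrete logarithms give modular forms

We use Shintani's regularisation; see [So]. Suppose $f$ is a finite linear combination of indicator functions of sets $x+\mathbb Nv_1+\dots+\mathbb Nv_k\subset L$, with the $v_i$ linearly independent over $\mathbb Q$. Form the same combination of the functions $e^{zx}\prod(1-e^{zv_i})^{-1}$, and let $\sum^*f$ be its constant term at $z=0$. This is well defined and invariant under $x\mapsto tx$ for $t\in L^\times$. It vanishes on functions invariant under a nonzero translation.

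For $x$ of rank one, regard $\ker x$ and $\operatorname{im}x$ as cusps. Define, bi-additively,
$$I_1([r],Y)(x)=-\tfrac12\,1_{\ker x=r}\;([\operatorname{im}x]-[\tau_2])\cdot Y,$$
$$I_2(X,[r])(x)=-\tfrac12\,1_{\operatorname{im}x=r}\;X\cdot([\ker x]-[\tau_1]).$$
Both are zero on matrices of other ranks. Extend $I$ to $\det x=0$ by $I=I_1+I_2$. For $t$ as in (2.1), each of $I,I_1,I_2$ satisfies
$$I(X,Y)(tx)=\operatorname{sgn}(N_{L/\mathbb Q}y)\,I(g_1X,g_2Y)(x).\tag{3.1}$$

Fix $N$ prime to $p$. Call a function $L\to p^{-C}\mathcal O$ *periodic* if it is supported on $\Lambda$ and invariant under translation by $N\Lambda$.

For periodic $\phi$, the regularised sums of $\phi I$, $\phi I_i$ and $\phi h_{r,r'}$ over $\det x=n$ lie in $p^{-C}\mathcal O$, uniformly in the cusps. Indeed, decompose the divisors into translates of $Z_0$. Only cones of dimension at most two occur. Their generators are $N$ times primitive rank one matrices, hence $p$-adic units.

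**Lemma 3.1.** *For periodic $\phi$, the following series is $N^2$-modular:*
$$\mathcal R(\phi;X,Y)=\sum_{n\ge0}q^n\sum\nolimits^*_{\det x=n}\phi(x)I(X,Y)(x).$$

*Proof.* After a change of coordinates we may take $X=Y=Z_0$ and $\phi=\phi_1(a,d)\phi_2(c,-b)$, with integer-valued $\phi_i$.

On $\det x=0$, the last expression in (2.2) equals $\frac14(\operatorname{sgn}ac-\operatorname{sgn}bd)+\frac14(\operatorname{sgn}cd-\operatorname{sgn}ab)$. The two summands differ from $I_1$ and $I_2$ by multiples of differences of indicator functions of coordinate planes. These contribute nothing to $\sum^*$.

So $\mathcal R$ is the constant term in $z$ of a product of two Kronecker series
$$\sum_{a,d}\tfrac12(\operatorname{sgn}a+\operatorname{sgn}d)\,\phi_i(a,d)\,e^{z(av+dv')}q^{ad},$$
where $v,v'\in L$ are $p$-adic units. Such a series has at most a simple pole, with residue independent of $q$. Its $z^0$ coefficient is Hecke's weight one Eisenstein series on $\Gamma_1(N^2)$. Its $z^1$ coefficient is a combination of weight two Eisenstein series, including $E_2$. Hence $\mathcal R$ is a weight two form on $\Gamma_1(N^2)$ plus a multiple of $E_2$. Its coefficients are bounded, so (K1) and (K2) apply. ∎

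A *logarithmic pair* $(\phi,\Phi)$ consists of an $\mathcal E$-invariant periodic function $\Phi$ and a function $\phi:\Lambda\to p^{-C}\mathcal O$ with $\Delta_i\phi\approx\log(\epsilon_i)\Phi$. An example, with exact equality away from $0$, is $(\Phi\log,\Phi)$. Put
$$\mathcal G_{\mathbf r}(\phi,\Phi)=\sum_{\det x>0}\mathcal D_{\mathbf r}(x)\phi(x)q^{\det x}-\log\epsilon_1\sum\nolimits^*\Phi I_1([r_1],Z_2)-\log\epsilon_2\sum\nolimits^*\Phi I_2(Z_1,[r_2]),$$
and $\mathcal G=\mathcal G_{(\infty,\infty)}$.

**Proposition 3.2.**

1. *If $(\phi,\Phi)$ is a logarithmic pair and $\phi$ is periodic, then $\mathcal G_{\mathbf r}(\phi,\Phi)$ is $N^2$-modular.*
2. *Let $t=y/\bar y$ with $N_{L/\mathbb Q}y<0$. Suppose $\Phi$ and $\Phi^t(x)=\Phi(tx)$ are both periodic and $\mathcal E$-invariant. Put $\Psi=\Phi+\Phi^t$. Then $\mathcal G(\Psi\log,\Psi)$ is $N^2$-modular.*
3. *The constant term of $\mathcal G(1_\Lambda\log,1_\Lambda)$ lies in $\mathbb Q\log\epsilon_1+\mathbb Q\log\epsilon_2$.*

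*Proof.* (1) Summation by parts gives $\sum^*\phi\,\Delta_if\approx-\log\epsilon_i\sum^*\Phi f$ and $\sum^*\Phi\,\Delta_if=0$. So the term $\Delta_1\Delta_2h$ contributes $\approx0$. Also
$$I_1(Z_1,Z_2)=\Delta_1I_1([r_1],Z_2),\qquad I_2(Z_1,Z_2)=\Delta_2I_2(Z_1,[r_2]).$$
Hence $\mathcal G_{\mathbf r}(\phi,\Phi)\approx\mathcal R(\phi;Z_1,Z_2)$.

(2) Changing $h$ by a finite function does not change $\mathcal G_{\mathbf r}(\Phi\log,\Phi)$. Now replace $r_1$ by $r_1'$, and put $X=[r_1']-[r_1]$. Then $\mathcal D_{\mathbf r}$ changes by $\Delta_1$ of the finite function
$$I(X,Z_2)-\Delta_2(h_{r_1',r_2}-h_{r_1,r_2}).$$
So $\mathcal G_{\mathbf r}(\Phi\log,\Phi)$ changes by $-\log\epsilon_1\,\mathcal R(\Phi;X,Z_2)$. This includes the constant term, because $\sum^*\Phi\,\Delta_iI_2(X,[r_2])=0$ for both $i$. The same argument applies to $r_2$. Thus the series is independent of $\mathbf r$ up to $N^2$-modular series.

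Substitute $x\mapsto tx$ and use (3.1). With $\mathbf r'=(g_1r_1,g_2r_2)$ we obtain
$$\mathcal G_{\mathbf r}(\Phi\log,\Phi)=-\mathcal G_{\mathbf r'}(\Phi^t\log,\Phi^t)-\log t\cdot\mathcal G_{\mathbf r'}(\Phi^t,0).$$
The last term is $N^2$-modular by (1).

(3) The function $I_1([\infty],Z_2)$ is a rational constant on a double cone spanned by primitive vectors $v$ and $\epsilon_2^{-1}v$, with half weight on its boundary. Rays and points contribute rational numbers. The half-open cone contributes
$$\sum\Big(B_1(a)B_1(b)+\tfrac12B_2(a)\epsilon_2+\tfrac12B_2(b)\epsilon_2^{-1}\Big),$$
summed over the lattice points $av+b\epsilon_2^{-1}v$ with $0\le a,b<1$. Since both vectors are primitive, $a$ and $b$ run through the same set. So the sum is rational. The same holds for $I_2$. ∎

## 4. Theta series and the numbers $u(n)$

### 4.1 Characters

Let $T$ be the $\mathbb Q$-torus $\{t\in L^\times:t\bar t=1\}$, and let $T(\mathbb Q)^+$ be the kernel of $\psi_\infty$. Put
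$$U_T=\{u_1/\bar u_2:\ u_i\in\widehat{\mathcal O}_i^\times,\ Nu_1=Nu_2\}.$$
This compact open group stabilises $\widehat\Lambda$, and $\mathcal E$ has finite index in $T(\mathbb Q)\cap U_T$. The map $y\mapsto y/\bar y$ on finite ideles induces
$$G\ \cong\ T(\mathbb Q)^+\backslash T(\mathbb A_f)/U_T.\tag{4.1}$$
Indeed, it is onto by Hilbert 90. A quotient $t_1/\bar t_2$ of ideles of $K_1$ and $K_2$ determines $(t_1,t_2)$ up to a rational idele. So (2.1) shows that $y$ is in the kernel exactly when both $N_{L/K_i}y$ are trivial in $\mathrm{Pic}^+(\mathcal O_i)$.

Under (4.1), every complex conjugation in $G$ is the class $g_\infty$ of $T(\mathbb Q)\smallsetminus T(\mathbb Q)^+$. Call a character $\varphi$ of $G$ *odd* if $\varphi(g_\infty)=-1$.

For each odd $\varphi$ choose a finite order Hecke character $\psi$ of $L$ with $\psi(y/\bar y)=\varphi(y)$. It exists by Tate's theorem on lifting projective representations. After twisting by a character of $F$, we may assume that $\psi$ is trivial at the places above $p$ and equals $\psi_\infty$ at infinity. Then $\rho=\mathrm{Ind}_L^F\psi$ corresponds to a cuspidal Hilbert modular representation $\pi$ of parallel weight one. Choose a basis in which
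$$\rho|_{G_L}=\begin{pmatrix}\psi&\\&\bar\psi\end{pmatrix},\qquad \rho(\mathrm{Fr}_{\mathfrak p})=\begin{pmatrix}&1\\1&\end{pmatrix},\qquad \rho(\mathrm{Fr}_{\mathfrak p'})=\begin{pmatrix}&\beta\\\beta^{-1}&\end{pmatrix}.$$
Here $\bar\psi(y)=\psi(\bar y)$, and $\beta$ is a root of unity. Let $\mathfrak P,\mathfrak P'$ be the primes of $H$ belonging to these Frobenius elements, with $\mathfrak P$ given by our embedding.

Fix a finite set $S$ of rational primes with $p\notin S$. We require that, outside $S$, the field $H$ and all the $\psi$ are unramified, $\delta$ is a unit, and $\Lambda$ agrees with $\mathcal O_L$. We also require that the places above $S$ generate $G$ and the class group of $L$.

Represent each element of $G$ by an idele $y$ supported above $S$, and put $\Lambda_y=(y/\bar y)\Lambda$. By (2.1), this is the lattice of §2 for the pair defining $J_y(n)$. The new vectors $\mathbf v_i$ differ from the old by matrices whose determinants are positive with product one. So the functions $\nu$, $\det$ and $s$ on $L$ are unchanged, and §§2–3 apply to each $\Lambda_y$.

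Let $\nu\gg0$, and let $f$ be a compactly supported $U_T$-invariant function on $\{x\in\mathbb A_{L,f}:x\bar x=\delta\nu\}$. Then
$$\frac1{|G|}\sum_{y\in G}\varphi(y)^{-1}\sum_{\substack{x\in L^\times/\mathcal E\\ \nu(x)=\nu}}s(x)f(x\bar y/y)=c_0\int_{x\bar x=\delta\nu}f(x)\psi(x)\,dx,\tag{4.2}$$
with a fixed $c_0\in\mathbb Q^\times$. This follows from (4.1) and the identity $\psi_f(x\bar y/y)=\psi_\infty(x)\varphi(y)^{-1}$. If $\delta\nu$ is not a norm, both sides vanish by Hasse's norm theorem.

### 4.2 Fourier coefficients

Let $\pi'$ be a unitary cuspidal representation of parallel weight $k$, with Galois representation $\rho'$. Let $\mathcal K(\pi'_v)$ be the Kirillov model of $\pi'_v\otimes|\det|^{-k/2}$ for the standard additive character. We use the following facts from [JL, §§1–4, 11–12].

- A vector $W'\in\bigotimes'_v\mathcal K(\pi'_v)$ gives a Hilbert cusp form with Fourier coefficients $W'(\nu)$. Its diagonal restriction $\sum_{\nu\gg0}W'(\nu)q^{\operatorname{Tr}\nu}$ has weight $2k$. Its level is given by the stabiliser of $W'$ in $\mathrm{SL}_2(\mathbb A_f)$.
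- At an unramified place, the spherical vector takes the value $\operatorname{tr}\mathrm{Sym}^j\rho'(\mathrm{Fr}_v)$ on elements of valuation $j\ge0$, and vanishes elsewhere.
- The map $f\mapsto\big(\nu\mapsto\int_{x\bar x=\delta\nu}f\psi\,dx\big)$ is $\mathrm{SL}_2(F_v)$-equivariant from the Weil representation of $(L_v,x\bar x/\delta)$ to $\mathcal K(\pi_v)$.

Take $f=1_{\widehat\Lambda}$ in (4.2). Write $j=\operatorname{ord}_{\mathfrak p}\nu$ and $j'=\operatorname{ord}_{\mathfrak p'}\nu$; from now on $j,j'\ge0$. The factor at $p$ is $1$ if $j,j'$ are even, and $0$ otherwise. Let $W(\nu)$ be the product of the other factors, and let $W_S$ be its part above $S$, including $c_0$. Since $(M_2(\mathbb Z),\det)$ is even unimodular, $W_S$ is fixed by $\mathrm{SL}_2(\mathbb Z_S)$. There are no weight two forms of level one, so
$$\sum_{\operatorname{Tr}\nu=n,\ j,j'\text{ even}}W(\nu)=0=\sum_{\operatorname{Tr}\nu=n,\ j,j'\text{ odd}}W(\nu).\tag{4.3}$$
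For the second equality, translate $W_S$ by $\mathrm{diag}(p,1)$, which normalises $\mathrm{SL}_2(\mathbb Z_S)$.

We must keep level one at $S$ while deforming $\pi$. Let $\mathcal P$ be the polynomial ring over $\overline{\mathbb Q}$ in symbols $\mathbf t(g),\mathbf d(g)$, for $g$ in the Weil groups of the places $v\nmid p$. Its elements are evaluated at $\rho'$ by taking traces and determinants. Fix a compact open $U_S\subset \mathrm{GL}_2(F_S)$ fixing the new vector of $\pi_S$, and small enough to be neat in the sense of §6.

**Lemma 4.1.** *There are $\mathbf W_S(z)\in\mathcal P$, for $z\in F_S^\times$, involving only places above $S$, with these properties.*

1. *Their coefficients lie in one number field and have denominators bounded at $p$. They vanish for $z$ outside a compact subset of $F_S$.*
2. *Their value at $\rho$ is $W_S(z)$, and $\mathbf W_S(p^2z)=\mathbf W_S(z)$.*
3. *If $\pi'$ has a $U_S$-fixed vector, their values at $\rho'$ form an $\mathrm{SL}_2(\mathbb Z_S)$-fixed vector of $\mathcal K(\pi'_S)$.*

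*Proof.* Only finitely many semisimple inertial types occur at level $U_S$, and traces of inertia separate them. After multiplying by a fixed polynomial, we need only consider those $\pi'$ with the inertial type of $\pi_S$.

The indicator function $f_0$ of the units lies in every $\mathcal K(\pi'_S)$. It is fixed by an open subgroup independent of $\pi'$, because conductors are bounded. By irreducibility, $W_S=\sum c_i\pi(g_i)f_0$ with algebraic $c_i$. Averaging over a finite quotient of $\mathrm{SL}_2(\mathbb Z_S)$, we may assume that $\sum c_i\pi'(g_i)f_0$ is invariant for every $\pi'$.

It remains to express the values of $\pi'_v(g)f_0$ as polynomials. The Borel subgroup acts by explicit formulas. So by the Bruhat decomposition it suffices to apply the Weyl element to a fixed compactly supported function. By the local functional equation, the resulting values are fixed combinations of Laurent coefficients of finitely many factors $\gamma(s,\rho'_v\otimes\mu)$, up to powers of $Nv^{1/2}$. These factors depend only on the semisimplification of $\rho'_v$.

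Each $\gamma$-factor is an $\varepsilon$-factor times a ratio of $L$-factors. The $\varepsilon$-factor is a regular function on the variety of parameters of the given inertial type, hence a fixed polynomial in traces and determinants. The coefficients of the $L$-factors are symmetric functions of Frobenius on inertia invariants. If the invariants have dimension two, these are integer polynomials in a trace and a determinant. If they have dimension one, these are averages of traces over a fixed finite quotient of inertia. This proves (1) and (3).

Invariance under $\mathrm{diag}(p,p^{-1})$ shows that $z\mapsto p^2z$ multiplies our vectors by $\prod_{v\mid S}\det\rho_v(p)=\prod_{v\mid p}\det\rho_v(p)^{-1}=1$. So we may use the same polynomial for $z$ and $p^2z$. ∎

Let $\mathbf W(\nu)\in\mathcal P$ be $\mathbf W_S(\nu)$ times the spherical polynomials at the other places $v\nmid p$. Its value at $\rho$ is $W(\nu)$.

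### 4.3 The algebraic numbers

Write $\overline{\mathbb Q}\otimes H^\times$ additively. Let $\mathcal U_\varphi$ be the subspace on which $G$ acts by $\varphi^{-1}$. For each prime $\mathfrak L$ of $H$, choose a generator $a$ of $\mathfrak L^{h_H}$, where $h_H$ is the class number. Put
$$\xi_{\mathfrak L}=\frac1{h_H}\sum_{g\in G}\varphi(g)\otimes ga\in\mathcal U_\varphi .$$

Elements of $\mathrm{Gal}(H/F)\smallsetminus G$ are involutions. So if $g\notin G_L$ lies in the Weil group at $v$, then $g^2$ lies in the Weil group of a prime $\mathfrak L$ of $H$, with some degree $\deg g^2$. Let $\partial_0:\mathcal P\to\mathcal U_\varphi$ be the derivation at $\rho$ given by $\partial_0\mathbf d=0$ and
$$\partial_0\mathbf t(g)=\begin{cases}0&g\in G_L,\\-2\rho_{12}(g)\deg(g^2)\,\xi_{\mathfrak L}&g\notin G_L.\end{cases}$$
Define
$$u_\varphi(n)=\frac14\sum_{\nu\gg0,\ \operatorname{Tr}\nu=n}\begin{cases}jW(\nu)\,\xi_{\mathfrak P}&j,j'\text{ even},\\-\partial_0\mathbf W(\nu)&j\text{ odd},\ j'\text{ even},\\ j'\beta W(\nu)\,\xi_{\mathfrak P'}&j,j'\text{ odd},\\0&j\text{ even},\ j'\text{ odd}.\end{cases}\tag{4.4}$$
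We claim that
$$u_\varphi(np^2)=u_\varphi(n).\tag{4.5}$$
By (4.3) we may replace $j'$ by $j'-1$ in the third line. Then terms with $j=j'\le1$ vanish. If $j\ne j'$, then $\min(j,j')=\operatorname{ord}_p\operatorname{Tr}\nu$. So every contributing $\nu$ of trace $np^2$ is divisible by $p^2$. Dividing by $p^2$ preserves $\mathbf W$ and lowers $j,j'$ by two, which has no effect by (4.3).

All choices so far are algebraic. Now fix an **arbitrary** embedding $\iota$ of the coefficient field $\overline{\mathbb Q}$ into $\overline{\mathbb Q}_p$. Use it for $\varphi$, $\psi$ and all Fourier coefficients, and put $\log(c\otimes a)=\iota(c)\log a$. The embedding of $H$ stays fixed.

## 5. Auxiliary primes

Let $\mathcal B$ be the group of $S$-units $t$ of $L$ with $t\bar t=1$. Choose a narrow ray class field $H_M\supset H$ of $L$, with $M$ an integer supported on $S$. Take $M$ divisible enough that integers congruent to $1$ modulo $M$ preserve $\Lambda$.

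**Lemma 5.1.** *For each $m$ there are primes $\mathfrak Q_i=(\varpi_i)$ of $L$, for $i=1,2$, with these properties.*

1. *They lie over distinct completely split primes $\ell_i\equiv1\pmod{p^{m+2}}$, which avoid any given finite set.*
2. *$\varpi_i\equiv1\pmod M$, and $\varpi_i$ is negative at exactly one real place.*
3. *There is a homomorphism $\lambda:(\mathcal O_L/\mathfrak Q_1\mathfrak Q_2)^\times\to A$ with $\lambda=\log$ on $\mathcal B$.*

*Proof.* The field $H_M$ is unramified at $p$, so it is linearly disjoint from $L(\mu_{p^\infty})$ over $L$. Choose $g_1\in G_L$ fixing $\mu_{p^\infty}$ and acting on $H_M$ as a complex conjugation.

Trivialise $\mathbb Z_p(1)$. By Kummer theory, the absolute Galois group of $H_M(\mu_{p^\infty})$ has open image in $\mathrm{Hom}(\mathcal B,\mathbb Z_p)$. On $\mathcal B$, the logarithm takes values in the trace zero line of $\mathbb Q_{p^2}$. So it is a fixed multiple of the Kummer character of some $g_0$ in this group. Put $g_2=g_0g_1$.

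By Chebotarev, choose $\mathfrak Q_i$ with Frobenius $g_i$ in $H_M(\mu_{p^{m+2}},\mathcal B^{1/p^m})$. Let $\lambda$ be the same fixed multiple of the difference of the two $p^m$-th power residue symbols. ∎

Put $N=\ell_1\ell_2$, and let $Q$ be the set of the two primes of $F$ below the $\mathfrak Q_i$. For odd $\varphi$ we have $\psi(\mathfrak Q_i)=-\psi(\bar{\mathfrak Q}_i)$.

Every idele class of $L$ has a representative $z$ that is a unit at the finite places outside $S$, unique up to $S$-units. So
$$\eta(z)=\lambda(z/\bar z)-\log(z_{\mathfrak p}/\bar z_{\mathfrak p})$$
defines a homomorphism $\eta:G_L\to A$. It is trivial at the places above $S$, and $\eta(\bar z)=-\eta(z)$. In particular $\eta\approx0$ on the ideles of $F$.

Let $\mathfrak N$ run over the four ideals obtained by choosing one prime of $L$ above each $v\in Q$. Let $\eta_{\mathfrak N}$ be the sum of the two local components of $\eta$ at $\mathfrak N$. Then $\eta_{\mathfrak N}=\log$ on $\mathcal B$. On each $\Lambda_y$ define periodic functions
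$$\Phi_0(x)=\tfrac14\sum_{\mathfrak N}1_{(x,\mathfrak N)=1},\qquad \Phi_1(x)=\tfrac14\sum_{\mathfrak N}1_{(x,\mathfrak N)=1}\,\eta_{\mathfrak N}(x),$$
lifting the values to $p^{-C}\mathcal O$. Then $(\Phi_1,\Phi_0)$ is a logarithmic pair. Put
$$\Theta_y=\sum_{x\in\Lambda_y/\mathcal E,\ \nu(x)\gg0}s(x)\big(\Phi_0(x)\log x-\Phi_1(x)\big)q^{\det x},$$
and let $\mathcal G_y$ be the series $\mathcal G(1_{\Lambda_y}\log,1_{\Lambda_y})$ for the lattice $\Lambda_y$.

**Proposition 5.2.** *The series $\mathcal G_y-\Theta_y$ is $N^2$-modular. Also $\Theta_{yg_\infty}\approx-\Theta_y$.*

*Proof.* Proposition 2.1 gives $\Theta_y\approx\mathcal G(\Phi_0\log,\Phi_0)-\mathcal G(\Phi_1,\Phi_0)$. The second term is $N^2$-modular by Proposition 3.2(1). On $\Lambda_y$ we have
$$\Phi_0=\prod_{i=1,2}\Big(1-\tfrac12\big(1_{\varpi_i\Lambda_y}+1_{\bar\varpi_i\Lambda_y}\big)\Big).$$
So $\Phi_0-1_{\Lambda_y}$ is a combination of functions $\Phi+\Phi^t$ with $t=\varpi_i/\bar\varpi_i$. Proposition 3.2(2) gives the first claim.

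By (4.1), $\Lambda_{yg_\infty}=t\Lambda_y$ for some $t\in\mathcal B$ with $\psi_\infty(t)=-1$. Multiplication by $t$ reverses $s$ and preserves $\Phi_0\log-\Phi_1$. This gives the second claim. ∎

## 6. Deforming the theta series

Fix an odd $\varphi$. Let $D/F$ be the totally definite quaternion algebra split at all finite places. Put $\Sigma=\{\mathfrak p,\mathfrak p'\}\cup Q$; we also allow $Q=\emptyset$.

Consider $\mathcal O$-valued functions on $D^\times\backslash \mathrm{GL}_2(\mathbb A_{F,f})$. Take level $U_S$ at $S$, and maximal level outside $S\cup\Sigma$. At $v\in Q$ take the matrices that are upper unipotent modulo $v$. At $p$ take those that are upper unipotent modulo $p^r$. *Neat* means that all arithmetic stabilisers are trivial modulo the centre, even with maximal level outside $S$. This holds for small $U_S$.

For $v\in\Sigma$ and $z\in\mathcal O_v\smallsetminus0$, put $\chi_v(z)=\sum_{b\bmod z}\left(\begin{smallmatrix}z&b\\0&1\end{smallmatrix}\right)$. Let $\mathbb T_Q$ be the inverse limit over $r$ of the algebras generated on the ordinary parts by these operators and the unramified operators $T_v,S_v$. Its *classical points* are those of finite level. We use the following results.

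- **(H1)** A classical point gives a cuspidal $\pi'$ of parallel weight two. Its Galois representation $\rho'$ is compatible with $\pi'_v$ at $v\nmid p$. At $v\in\Sigma$, the eigenvalues $\chi_v$ form a character that is a quotient of $\rho'|_{G_v}$, and the eigenvector in $\mathcal K(\pi'_v)$ is $\chi_v1_{\mathcal O_v}$. Traces and determinants interpolate to $\mathbf t,\mathbf d:G_F\to\mathbb T_Q$ [Ca, T, W].
- **(H2)** Ordinary forms of a fixed $p$-adic weight have finite rank, and each $\mathcal O$-point of $\mathbb T_\emptyset$ has an eigenvector. Every ordinary stabilisation of a weight one newform of this tame level gives such a point [H2, W].

A *stabilisation* is a triple $(\alpha,\alpha',\mathfrak N)$ with $\alpha,\alpha'\in\{\pm1\}$. It defines an eigensystem $\mathfrak f$ with Galois representation $\rho$ and unramified characters $\chi_v$, given by
$$\chi_{\mathfrak p}(p)=\alpha,\qquad\chi_{\mathfrak p'}(p)=\alpha',\qquad\chi_v=\psi_{\bar{\mathfrak Q}}\quad(v\in Q),$$
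where $\mathfrak Q$ is the factor of $\mathfrak N$ above $v$. Put $\chi_v'=\mathbf d/\chi_v$. At $\mathfrak f$ we have $\chi_v'(\mathrm{Fr}_v)=-\chi_v(\mathrm{Fr}_v)$ for all $v\in\Sigma$.

A *derivation* will mean a continuous $\mathcal O$-linear derivation $\partial:\mathbb T_Q\to A$ at $\mathfrak f$ with $\partial\mathbf d=0$. Write $\dot\chi_v=\partial\chi_v/\mathfrak f(\chi_v)$.

The Hecke action at finite level is semisimple except where $\chi_v=\chi_v'$ for some $v\in Q$. So an element vanishing at all classical points is killed by $\prod_{v\in Q}(\chi_v-\chi_v')(\mathrm{Fr}_v)^2$. At $\mathfrak f$ this product is $4^{|Q|}$ times a unit. After increasing $C$, every derivation therefore factors through a reduced Hecke algebra of finite level. In particular, identities may be checked at classical points.

**Lemma 6.1.** *Suppose a derivation satisfies, on local units,*
$$\dot\chi_{\mathfrak p}=\log,\qquad\dot\chi_{\mathfrak p'}=0,\qquad\dot\chi_v=\eta_{\bar{\mathfrak Q}}\quad(v\in Q).\tag{6.1}$$
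*Then:*

1. *$\partial\mathbf t(g)\approx\eta(g)(\psi(g)-\bar\psi(g))$ for $g\in G_L$, and $\dot\chi_v\approx\eta_{\bar{\mathfrak Q}}$ for $v\in Q$;*
2. *$\partial\mathbf t(g)\approx\alpha\log\partial_0\mathbf t(g)$ for $g\notin G_L$ in a Weil group at $v\nmid p$;*
3. *$\dot\chi_{\mathfrak p}(p)\approx-\log\xi_{\mathfrak P}$ and $\dot\chi_{\mathfrak p'}(p)\approx-\alpha\alpha'\beta\log\xi_{\mathfrak P'}$.*

*If instead $Q=\emptyset$ and both $\dot\chi_v$ vanish on units, then $\partial\approx0$.*

*Proof. Step 1: a cocycle.* We use Wiles's construction [W]. Lift $g_\infty$ to a complex conjugation with $\rho(g_\infty)=\mathrm{diag}(1,-1)$. Put
$$\mathbf a^\pm(g)=\tfrac12\big(\mathbf t(g)\pm\mathbf t(g_\infty g)\big),\qquad \mathbf x(g,g')=\mathbf a^+(gg')-\mathbf a^+(g)\mathbf a^+(g'),$$
$$\boldsymbol\rho(g)=\begin{pmatrix}\mathbf a^+(g)&\mathbf x(g,\mathrm{Fr}_{\mathfrak p})/\mathbf z\\ \mathbf x(\mathrm{Fr}_{\mathfrak p},g)&\mathbf a^-(g)\end{pmatrix},\qquad \mathbf z=\mathbf x(\mathrm{Fr}_{\mathfrak p},\mathrm{Fr}_{\mathfrak p}).$$
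This specialises to $\rho'$ wherever $\mathbf z\ne0$, and to $\rho$ at $\mathfrak f$, where $\mathbf z=1$. The identities below hold at all classical points after multiplication by a fixed power of $2\mathbf z$. So we may differentiate them.

Thus $c(g)=\partial\boldsymbol\rho(g)\rho(g)^{-1}$ is a cocycle of trace zero. The entry $c_{11}$ is a homomorphism on $G_L$, anti-invariant under $\mathrm{Gal}(L/F)$. The entry $c_{21}$ is a homomorphism on $G_H$, and conjugation by $G$ multiplies it by $\varphi^{-1}$. Both are $\approx0$ on inertia outside $\Sigma$, since the local unit groups above $S$ have fixed finite $p$-parts.

*Step 2: local conditions.* For $v\in\Sigma$ and $g\in G_v$, (H1) gives
$$(\boldsymbol\rho(\mathrm{Fr}_v)-\chi_v'(\mathrm{Fr}_v))(\boldsymbol\rho(g)-\chi_v(g))=0.$$
If $g\in G_v\cap G_H$, the second factor vanishes at $\mathfrak f$. Differentiate and read the first column. On the respective groups $G_v\cap G_H$ we get
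$$\dot\chi_{\mathfrak p}\approx c_{11}+\alpha c_{21},\qquad\dot\chi_{\mathfrak p'}\approx c_{11}+\alpha'\beta c_{21},\qquad\dot\chi_v\approx c_{11}\ \text{ at }\bar{\mathfrak Q}.\tag{6.2}$$

*Step 3: the diagonal entry.* By (6.1), (6.2) and anti-invariance, $c_{11}-\eta$ is unramified outside $p$. On the units above $p$ it is a combination of the two functions $\log(z/\bar z)$ at $\mathfrak p$ and $\mathfrak p'$, with coefficients $e_1,e_2$. It vanishes on the global units $\epsilon_1,\epsilon_2$. With suitable signs this says
$$(e_1+e_2)\log\epsilon_1\approx0\approx(e_1-e_2)\log\epsilon_2 .$$
Both logarithms are nonzero and the class group is finite. So $c_{11}\approx\eta$, which proves (1).

*Step 4: the off-diagonal entry.* Regard $b=\alpha c_{21}/2$ as a homomorphism on the idele classes of $H$. By (6.2), on the units at $\mathfrak P$,
$$2b(z)\approx\log(z\bar z)+\log(z/\bar z)=2\log z.$$
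Likewise $b$ is unramified above $\mathfrak p'$. At $v\in Q$, Frobenius acts by $-1$ on $b$ and by $\ell_i$ on tame inertia. The valuation of $\ell_i+1$ is bounded, so $b$ is unramified there too.

Apply the reciprocity law to a generator of $\mathfrak L^{h_H}$, using $b(gz)=\varphi(g)^{-1}b(z)$. For $\mathfrak L\nmid\mathfrak p$, it shows that $b\approx-\log\xi_{\mathfrak L}$ on a uniformiser at $\mathfrak L$. The same holds at $\mathfrak P$ for the uniformiser $p$. Now (6.2) gives (3), since $p\in H_{\mathfrak P}$ has norm $p^2$, and similarly at $\mathfrak P'$.

For $g\notin G_L$ we argue as in [BD, §3.4]. Differentiate the lower left entry of $\boldsymbol\rho(g^2)=\mathbf t(g)\boldsymbol\rho(g)-\mathbf d(g)$. This gives $\partial\mathbf t(g)\approx\rho_{12}(g)c_{21}(g^2)$, which is (2).

In the last case of the lemma, the same steps give $c_{11}\approx0$ and $b\approx0$. So $\partial\approx0$ on the topological generators $\mathbf t(g)$, $\mathbf d(g)$, $\chi_v(z)$. ∎

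**Lemma 6.2.** *For every stabilisation, $\mathfrak f$ is a point of $\mathbb T_Q$, and there is a derivation satisfying (6.1).*

*Proof.* Let $\omega=\det\rho\cdot\mathrm{cyc}^{-1}$. Let $\mathcal M_Q$ be the space of continuous ordinary $\mathcal O$-valued functions with central character $\omega$ and Iwahori level at $Q$, on which integral upper triangular matrices $\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$ at $p$ act by $\omega_p(d)$.

By (H2), $\mathfrak f$ occurs in $\mathcal M_\emptyset$. By the last part of Lemma 6.1, the Hecke algebra of $\mathcal M_\emptyset[1/p]$ has zero tangent space at $\mathfrak f$. So there is a fixed Hecke operator $T_0$ with $\mathfrak f(T_0)\neq0$ that maps $\mathcal M_\emptyset$ into the $\mathfrak f$-eigenspace. We choose $Q$ away from the finitely many primes appearing in $T_0$.

For $v\in Q$ with uniformiser $\varpi_v$, put $U_v=\chi_v(\varpi_v)$, $\alpha_v=\mathfrak f(U_v)$ and $w_v=\left(\begin{smallmatrix}0&1\\\varpi_v&0\end{smallmatrix}\right)$. For any $f$, the function $(U_v+w_v)f$ is the trace of $w_vf$ to level prime to $v$. Since $w_v^2=S_v$, the operator $U_v^2-S_v$ maps into the $v$-old forms. On old forms with $T_v=0$ we have $U_v^2=\alpha_v^2$. Hence
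$$T_Q=T_0\prod_{v\in Q}(U_v^2-S_v)(U_v+\alpha_v)$$
maps $\mathcal M_Q$ into the $\mathfrak f$-eigenspace. The number $\mathfrak f(T_Q)=\mathfrak f(T_0)\prod_v2\alpha_v^3(1+Nv^{-1})$ has bounded valuation.

This eigenspace is nonzero, because $U_v+\alpha_v$ is injective on spherical vectors with $T_v=0$. Indeed, a vector in its kernel would be an eigenvector of $\mathrm{diag}(1,\varpi_v)=T_v-U_v$. It would then span a character of $\mathrm{GL}_2(F_v)$, on which $T_v\ne0$. Choose an eigenvector $f\in\mathcal M_Q$ and a point $g_0$ with $f(g_0)=1$.

Now take coefficients in $(\mathcal O/p^m)[X]/(X^2)$. Multiply the transformation character at $\Sigma$ by $1+Xp^C\sum_v\dot\chi_v(a_v/d_v)$, with $\dot\chi_v$ as in (6.1). By neatness the functions can be prescribed freely on orbit representatives. So the resulting ordinary space $\widetilde{\mathcal M}$ lies in a Hecke-equivariant exact sequence
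$$0\to\mathcal M_Q/p^m\xrightarrow{X}\widetilde{\mathcal M}\to\mathcal M_Q/p^m\to0.$$
Lift $f$ to $\tilde f\in\widetilde{\mathcal M}$. For $B\in\mathbb T_Q$ define $\partial_1B$ by
$$\big((B-\mathfrak f(B))T_Q^2\tilde f\big)(g_0)=X\,\partial_1B .$$
The ideal $(\ker\mathfrak f)T_Q$ kills both ends of the sequence, so its square kills $\widetilde{\mathcal M}$. Thus $\partial_1$ kills $\mathcal O+(\ker\mathfrak f)^2$ and is a derivation. It kills $\mathbf d$, since the central character is unchanged. Dividing it by $p^C\mathfrak f(T_Q)^2$ gives (6.1). ∎

## 7. Proof of Theorem A

Put $\Theta_\varphi=|G|^{-1}\sum_y\varphi(y)^{-1}\Theta_y$.

**Proposition 7.1.** *For odd $\varphi$, the series $\Theta_\varphi-2\sum_{n\ge1}\log u_\varphi(n)\,q^n$ is $N$-modular.*

*Proof.* Let $\mathbf W^Q$ be $\mathbf W$ with the factors at $Q$ omitted. Define
$$\mathbf F=\sum_{\nu\gg0}\mathbf W^Q(\nu)\prod_{v\in\Sigma}\chi_v(\delta\nu)1_{\mathcal O_v}(\nu)\;q^{\operatorname{Tr}\nu},$$
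a series with coefficients in $p^{-C}\mathbb T_Q$. For each of the sixteen stabilisations take the derivation of Lemma 6.2. Let $\dot F$ be the average of the sixteen series $\partial\mathbf F$. We show that $\dot F$ is $N$-modular, and then compute it.

*Modularity.* By Lemma 4.1 and (H1), every classical specialisation of $\mathbf F$ is a cusp form of weight four on some $\Gamma_1(Np^r)$. Each $\partial$ factors through a reduced Hecke algebra of finite level. That algebra is free over $\mathcal O$, so $\partial$ lifts to a linear functional with values in $p^{-C}\mathcal O$. This functional is a linear combination of classical points. By (K1), $p^C\partial\mathbf F$ is a Katz form of tame level $N$.

An element $d\in\mathbb Z_p^\times$ acts on $\mathbf F$ by $d^4\prod_{v\mid p}\chi_v(d)^2\boldsymbol\omega_v(d)^{-1}$, where $\boldsymbol\omega$ is the central character. At $\mathfrak f$ we have $\omega_v(d)=d$. So $d$ sends $\partial\mathbf F$ to
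$$d^2\big(\partial\mathbf F+2\log(d)\,\mathfrak f(\mathbf F)\big).$$
At each $v\in\Sigma$ the two Frobenius eigenvalues of $\rho$ are opposite. Hence the average of the two stabilised vectors is the spherical vector. By (4.3), the average of the $\mathfrak f(\mathbf F)$ is zero. So $\dot F$ has weight two and is $N$-modular.

*Computation.* Let $W_{\mathfrak N}$ and $V_{\mathfrak N}$ be $W$ and $\partial_0\mathbf W$ with the factors at $Q$ replaced by their stabilised values. Their averages over $\mathfrak N$ are $W$ and $\partial_0\mathbf W$.

The function $W_{\mathfrak N}$ is the integral defining $W$, restricted to $x$ prime to $\mathfrak N$. Let $W^\eta_{\mathfrak N}$ be the same integral with the extra factor
$$\eta_{\bar{\mathfrak N}}(\delta\nu)+\sum_{w\text{ not above }\Sigma}\eta_w(x).$$
By Lemma 6.1 and the Leibniz rule, the $\nu$-th term of $\partial\mathbf F$ is $\approx$
$$\alpha^j\alpha'^{\,j'}\Big[W_{\mathfrak N}(\nu)\big(\log\delta\nu-j\log\xi_{\mathfrak P}-\alpha\alpha'j'\beta\log\xi_{\mathfrak P'}\big)+W^\eta_{\mathfrak N}(\nu)+\alpha\log V_{\mathfrak N}(\nu)\Big].$$
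Here we used that $\eta$ is trivial above $S$.

Average over $\alpha,\alpha',\mathfrak N$. By (4.4), the terms involving $\xi_{\mathfrak P}$, $\xi_{\mathfrak P'}$ and $V_{\mathfrak N}$ give $-4\sum\log u_\varphi(n)q^n$.

What remains is the average of $W_{\mathfrak N}\log\delta\nu+W^\eta_{\mathfrak N}$, restricted to even $j,j'$. Unfold it by (4.2). The character $\eta$ vanishes on $L^\times$ and on the ideles $\bar y/y$. So the factor attached to a global element $x$ prime to $\mathfrak N$ is
$$\log(x\bar x)+\eta_{\bar{\mathfrak N}}(x\bar x)+\log(x/\bar x)-\eta_{\mathfrak N}(x)-\eta_{\bar{\mathfrak N}}(x)=2\big(\log x-\eta_{\mathfrak N}(x)\big).$$
Therefore $\dot F\approx2\Theta_\varphi-4\sum\log u_\varphi(n)q^n$. ∎

*Proof of Theorem A.* Put $\tilde u(n)=\sum_{\varphi\text{ odd}}u_\varphi(n)$. By Proposition 5.2 and the definition of $\mathcal U_\varphi$,
$$\Theta_y\approx\sum_{\varphi\text{ odd}}\varphi(y)\Theta_\varphi,\qquad y^{-1}\tilde u(n)=\sum_{\varphi\text{ odd}}\varphi(y)u_\varphi(n).$$
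Propositions 5.2 and 7.1 now show that
$$\tfrac12\mathcal G_y-\sum_{n\ge1}\log\big(y^{-1}\tilde u(n)\big)q^n$$
is $N^2$-modular. This series does not depend on $m$ or on the auxiliary primes. Lemma 5.1 provides two coprime values of $N$ for every $m$, so Lemma 1.1 applies. By Proposition 2.1 and (4.5), the ordinary projection is
$$a_y+\sum_{n\ge1}\Big(\log J_y(n)-\log y^{-1}\tilde u(n)\Big)q^n\ \in\ M_2(\Gamma_0(p),E).\tag{7.1}$$
Proposition 3.2(3) gives $a_y\in\mathbb Q\log\epsilon_1+\mathbb Q\log\epsilon_2$.

The elements $\tilde u(n)$ lie in $E_0\otimes H^\times$ for one number field $E_0$. They were defined before $\iota$ was chosen, and (7.1) holds for every $\iota$. Average (7.1) over the embeddings of $E_0$. This proves part 1, with
$$u(n)=[E_0:\mathbb Q]^{-1}(\operatorname{Tr}_{E_0/\mathbb Q}\otimes1)\,\tilde u(n)\in\mathbb Q\otimes H^\times .$$

For part 2, note that $\operatorname{ord}\xi_{\mathfrak P}=1$ and $\operatorname{ord}\xi_{\mathfrak L}=0$ for $\mathfrak L\nmid\mathfrak p$. The function $\operatorname{ord}x=j/2$ is invariant under $\mathcal B$, so only odd characters contribute to the sum below. Let $P_y(n)$ be $P(n)$ for the lattice $\Lambda_y$. Proposition 2.1, (4.2) and (4.4) give
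$$\operatorname{ord}P_y(n)=\frac12\sum_{\substack{x\in\Lambda_y/\mathcal E\\ \det x=n}}s(x)\operatorname{ord}x=\frac14\sum_{\varphi\text{ odd}}\varphi(y)\sum_{\substack{\operatorname{Tr}\nu=n\\ j,j'\text{ even}}}jW(\nu)=\operatorname{ord}y^{-1}\tilde u(n).$$
Now pass to the limit using (4.5), and average over $\iota$.

For part 3, only primes that do not split in $L/F$ occur in (4.4). If a rational prime splits in $K_1$ or $K_2$, every prime of $F$ above it splits in $L$. ∎
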